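\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Traveling waves and soliton resolution]
{Traveling Waves and Soliton Resolution for the Cubic Szeg\H{o} Equation on the Real Line}
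\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simple fractions $\frac{C}{x-p}$ are known to be the traveling waves in $H^{1/2}_+(\R)$ of the equation
\[
i\dt u=\Pi(|u|^2u),
\]
and to be orbitally stable in that space. We prove that the Hardy space $L^2_+(\R)$ contains no other traveling wave, and that orbital stability fails in $H^s_+$ for every $s\geq0$ other than $\frac12$. We then describe the long-time behavior in the $H^{1/2}$ norm of every $H^{1/2}_+$ solution, with no assumption on the spectrum of the Lax operator. The solution splits into traveling breathers and bubbles which concentrate at the scale $|t|^{-2+o(1)}$. For every $s<\frac12$, such a resolution fails for generic data in $H^s_+$.
\end{abstract}

\maketitle

\section{Introduction}

A global solution of a dispersive equation on the line is expected to separate, for large times, into solitary waves and a radiation which spreads out. The cubic Szeg\H{o} equation is an integrable model without dispersion, due to G\'erard and Grellier \cite{GG10} on the circle. Its study on the line was begun by Pocovnicu \cite{Po1}, who classified its traveling waves in $H^{1/2}$ and proved their stability. In this paper we determine in which Sobolev spaces these two results hold, and we identify what takes the place of the radiation.

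Write $(f,g)=\int_\R f\bar g$, $\|f\|^2=(f,f)$, $\hat f(\xi)=\int_\R e^{-ix\xi}f\,dx$ and $D=-i\partial_x$. Let $L^2_+$ be the space of $f\in L^2(\R)$ with $\hat f=0$ on $(-\infty,0)$. Its elements extend holomorphically to the upper half-plane $\C_+$. Let $\Pi$ be the orthogonal projector onto $L^2_+$, and put $H^s_+=H^s\cap L^2_+$. The equation is
\begin{equation}\label{eq:szego}
i\dt u=\Pi(|u|^2u),\qquad u(0)=u_0 .
\end{equation}
It is globally well-posed in $H^s_+$ for $s\geq\frac12$, and it conserves $\|u\|$ and
\[
\|u\|^2_{\dot H^{1/2}}=\frac1{2\pi}\int_0^\infty\xi|\hat u|^2d\xi=2\int_{\C_+}|u'|^2 ;
\]
see \cite{Po1}. G\'erard and Pushnitski \cite[Theorem 1.1]{GP2} proved that the flow maps extend to continuous, norm-preserving maps $\Phi(t)$ of $L^2_+$, with continuous orbits. By the solution with datum $u_0\in L^2_+$ we mean $u(t)=\Phi(t)u_0$. It is a \emph{traveling wave} if $u(t,x)=e^{-i\omega t}u_0(x-ct)$ for some $c,\omega\in\R$.

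Our first two results extend the classification of \cite{Po1} to the whole domain of this flow, and show that the stability theorem of \cite{Po1} is sharp on both sides.

\begin{theorem}\label{th:class}
The solution with datum $u_0\in L^2_+$ is a traveling wave if and only if $u_0=\frac{C}{x-p}$ with $C,p\in\C$ and $\im p<0$.
\end{theorem}

\begin{theorem}\label{th:stab}
Let $\phi=\frac C{x-p}$ with $C\neq0$ and $\im p<0$, and let $s\geq0$. The cylinder $\mathcal C=\{e^{i\theta}\phi(\cdot-y);\ \theta,y\in\R\}$ is stable in $H^s_+$ if and only if $s=\frac12$. More precisely, if $s\ne\frac12$, every $H^s_+$ neighborhood of $\phi$ contains a rational function $u_0$ such that
\[
\liminf_{|t|\to\infty}\dist_{L^2}(u(t),\mathcal C)\geq\|\phi\|\quad\text{if }s<\tfrac12,
\qquad
\lim_{|t|\to\infty}\|u(t)\|_{H^s}=\infty\quad\text{if }s>\tfrac12 .
\]
\end{theorem}

The second theorem comes from a description of all $H^{1/2}_+$ solutions. The Lax operator of \eqref{eq:szego} is the antilinear Hankel operator $H_uh=\Pi(u\bar h)$. It satisfies $(H_uf,h)=(H_uh,f)$, and by \cite[Lemma 3.5]{Po1}
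\begin{equation}\label{eq:HS}
\widehat{H_uh}(\xi)=\frac1{2\pi}\int_0^\infty\hat u(\xi+\eta)\overline{\hat h(\eta)}\,d\eta,
\qquad
\|H_u\|^2_{HS}=\frac1{2\pi}\|u\|^2_{\dot H^{1/2}} .
\end{equation}
For $u\in H^{1/2}_+$, let $\ld_1^2>\ld_2^2>\dots$ be the distinct positive eigenvalues of $H_u^2$. We call the $\ld_j>0$ the \emph{singular values of $u$}. Let $P_j$ be the orthogonal projector onto $E_j=\Ker(H_u^2-\ld_j^2)$, and put
\[
d_j=\dim E_j,\qquad c_j=\frac1{2\pi}\|P_ju\|^2 .
\]
These numbers are conserved by the flow, and $c_j>0$.

\begin{definition}
A \emph{breather of velocity $c$} is a solution $B$ whose datum is a nonzero rational function with $d_j=1$ and $c_j=c$ for all $j$.
\end{definition}

For a breather, $B(t,\cdot+ct)$ is quasi-periodic in $t$. The breathers with one singular value are the nonzero traveling waves.

\begin{definition}
For $\nu=(\alpha,\beta)\in\R\times(0,\infty)$ and $\eps>0$, put $x_\nu(t)=\alpha-\beta/t$ and
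\[
\Omega^\eps_\nu(t)=\big\{z\in\C_+;\ |z-x_\nu(t)|<|t|^{-2+\eps},\ \im z>|t|^{-2-\eps}\big\}.
\]
A \emph{bubble at $\nu$} is a family $R(t)\in H^{1/2}_+$, defined for large $|t|$, such that $\|R(t)\|\to0$ and $\int_{\C_+\setminus\Omega^\eps_\nu(t)}|R(t)'|^2\to0$ for every $\eps>0$, as $|t|\to\infty$.
\end{definition}

\begin{theorem}\label{th:res}
Let $u_0\in H^{1/2}_+$. There are breathers $B_c$, indexed by their velocities $c\in\V=\{c_1,c_2,\dots\}$, and bubbles $R_\nu$, indexed by an at most countable set $\NN\subset\R\times(0,\infty)$, such that
\begin{equation}\label{eq:res}
\limsup_{|t|\to\infty}\Big\|u(t)-\sum_{c\in\V'}B_c(t)-\sum_{\nu\in\NN'}R_\nu(t)\Big\|_{H^{1/2}}\longrightarrow0
\end{equation}
as the finite sets $\V'$ and $\NN'$ increase to $\V$ and $\NN$. Moreover:
\begin{itemize}
\item[(i)] The singular values of $B_c$ are the $\ld_j$ with $c_j=c$.
\item[(ii)] There are nonempty sets of indices $J_\nu$, $\nu\in\NN$, such that each $j$ belongs to exactly $d_j-1$ of them. The singular values of $R_\nu(t)$ converge to the $\ld_j$, $j\in J_\nu$, and $\|R_\nu(t)\|^2_{\dot H^{1/2}}\to2\pi\sum_{j\in J_\nu}\ld_j^2$.
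\item[(iii)] If $J_\nu$ is finite, then $R_\nu(t)$ is rational of degree $|J_\nu|$. For every $\eps>0$ and large $|t|$, the conjugates of its poles lie in $\Omega^\eps_\nu(t)$. In particular, if $|J_\nu|=1$, then $R_\nu(t)$ is a traveling wave profile of width $|t|^{-2+o(1)}$.
\item[(iv)] If $u_0$ is rational and $\nu=(\alpha,\beta)$, one can take
\[
R_\nu(t,x)=\widetilde B_\nu\big(t,\,t^2(x-\alpha)+2\beta t\big),
\]
where $\widetilde B_\nu$ is a breather of velocity $\beta$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:growth}
Let $u_0\in H^{1/2}_+$. For $0\le s<\frac12$, the resolution \eqref{eq:res} holds in $H^s$ without the bubbles. If $u_0$ has a multiple singular value, then for all $s>\frac12$ and $\eps>0$,
\[
\|u(t)\|_{H^s}\geq|t|^{2s-1-\eps}\quad\text{for large }|t|.
\]
\end{corollary}

\begin{remark}
Theorem \ref{th:res} also gives asymptotic stability. If $u_0$ is close to $\phi$ in $H^{1/2}_+$, then $H_{u_0}$ is close to the rank one operator $H_\phi$, so that $d_1=1$ and $c_1>\sum_{j\geq2}c_j$. Hence $B_{c_1}$ is a traveling wave, and $u(t)-B_{c_1}(t)\to0$ in $L^2(|x|>\eta|t|)$ for every $\eta>\sum_{j\geq2}c_j$.
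\end{remark}

Finally, the regularity assumed in Theorem \ref{th:res} cannot be lowered.

\begin{theorem}\label{th:generic}
Let $0\leq s<\frac12$. For every $u_0$ in a dense $G_\delta$ subset of $H^s_+$,
\[
\liminf_{t\to+\infty}\ \sup_{x\in\R}|u(t,x+i)|=0
\qquad\text{and}\qquad
\liminf_{t\to+\infty}\ \inf_{y\in\R}\|u(t,\cdot+y)-u_0\|=0 .
\]
\end{theorem}

By the first property, no traveling wave or breather emerges from such a solution. By the second, the solution does not disperse either.

The closest earlier work is the recent paper of G\'erard and Grellier \cite{GG26}. They prove \eqref{eq:res} under the hypothesis that all the singular values are simple, which by (ii) is exactly the case without bubbles. Before that, Pocovnicu \cite{Po2} had proved soliton resolution for generic rational data. She also showed that for rational data of degree two with a double singular value, one pole approaches the real axis and the $H^s$ norms grow like $|t|^{2s-1}$. G\'erard and Pushnitski \cite{GP1} developed the spectral theory of rational symbols with multiplicities, found many more growing rational solutions, and deduced that generic orbits in $H^1_+$ are unbounded. Their result contains the instability of $\mathcal C$ for $s=1$. The stability for $s=\frac12$ is \cite[Theorem 1.3]{Po1}, and we do not reprove it.

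We now describe the proofs. Theorem \ref{th:class} is proved in Section 2. Since $|u|^2u$ need not be a distribution, we replace the equation by a system for two bounded functions built from the resolvent of $H_u^2$. This system shows that a traveling wave lies in $H^1_+$, where \cite{Po1} applies. Section 3 constructs rational functions from spectral data, in the spirit of \cite{Po2,GP1}. In Section 4 we derive exact identities for the eigenfunctions of $H_{u(t)}$ from the explicit formula of \cite{GP2}, and a bound on their coefficients which is uniform in time.

Theorem \ref{th:res} is proved in Section 5. In each $E_j$, one eigenfunction travels with velocity $c_j$; this step adapts \cite{GG26}. The other $d_j-1$ eigenfunctions concentrate. We turn them into bubbles by projecting onto the space of Hankel operators. Section 6 contains the proofs of Theorems \ref{th:stab} and \ref{th:generic}. Below $H^{1/2}$, they rest on the fact that one singular value can be split into many at an arbitrarily small cost. Baire's theorem is then used as in \cite{GP1}.

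One question is left open. For non-rational data, we do not decide whether the $o(1)$ in the scale of the bubbles can be removed, nor whether the bubbles are rescaled breathers as in (iv). In particular, when $J_\nu$ is infinite, we describe $R_\nu$ only by its position, its scale and its singular values.

\section{Classification of traveling waves}

For $u\in L^2_+$, the operator $H_u$ is defined on those $f\in L^2_+$ for which $\widehat{u\bar f}$ is square integrable on $(0,\infty)$. By \cite[Section 3]{GP2}, it remains symmetric, $H_u^2$ is self-adjoint and non-negative, and $u_n\to u$ in $L^2_+$ implies $H_{u_n}^2\to H_u^2$ in the strong resolvent sense. For $\kappa>0$, put
\[
q=(H_u^2+\kappa)^{-1}u,\qquad h=H_uq,\qquad m=1-h .
\]

\begin{lemma}\label{lem:jost}
For every $u\in L^2_+$,
\begin{equation}\label{eq:sphere}
|m|^2+\kappa|q|^2=1\ \text{ a.e.},\qquad \Pi(u\bar m)=\kappa q .
\end{equation}
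Along every solution in $L^2_+$ we have, in the sense of distributions,
\begin{equation}\label{eq:mq}
i\dt m=|u|^2m-\kappa u\bar q,\qquad i\dt q=|u|^2q+u\bar m-\kappa q .
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $u\in H^1_+$. Write $H=H_u$, $K=H^2$ and $Tf=\Pi(|u|^2f)$. We have $\Pi(u\bar m)=u-Kq=\kappa q$ and $\Pi(u\bar q)=h$. Hence
\[
a=\bar um-\kappa\bar q\qquad\text{and}\qquad b=\bar uq-\bar h
\]
belong to $L^2_+$. The real function
\[
|m|^2+\kappa|q|^2-1=m(1+b)-qa-1=b-h-hb-qa
\]
lies in $L^1+L^2$ and has its spectrum in $[0,\infty)$. It therefore vanishes.

The Lax pair identity $H_{\Pi(|u|^2u)}=TH+HT-H^3$ of \cite{Po1} gives $\dt H=-i(TH+HT-H^3)$, and so $\dt K=-i[T,K]$. Since $i\dt u=Tu$, we obtain $i\dt q=Tq$ and $i\dt h=Th-Kh$. Now
\begin{align*}
Tq&=\Pi\big(u(b+\bar h)\big)=ub+u-\kappa q=|u|^2q+u\bar m-\kappa q,\\
Th&=\Pi\big(u(\bar u-\kappa\bar q-a)\big)=H(u-\kappa q)-ua=Kh-ua .
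\end{align*}
This proves \eqref{eq:mq}.

In general, let $u_n\in H^1_+$ tend to $u$ in $L^2_+$. Then $q_n\to q$ in $L^2$. Moreover, $\hat h_n\to\hat h$ uniformly on $(0,\infty)$ and $\|h_n\|^2=(u_n-\kappa q_n,q_n)\to\|h\|^2$, so $h_n\to h$ in $L^2$. As $m_n$ and $q_n$ are uniformly bounded, \eqref{eq:sphere} passes to the limit. We apply this at each time to a sequence of solutions. The right-hand sides of \eqref{eq:mq} converge in $L^1+L^2$, with bounds uniform in $t$, and so \eqref{eq:mq} also passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
By \cite[Theorem 1.2]{Po1}, the theorem holds for $u_0\in H^{1/2}_+$. It is thus enough to show that the datum $u\neq0$ of a traveling wave lies in $H^1_+$. Along the wave, $m$ and $q$ evolve as $m(x-ct)$ and $e^{-i\omega t}q(x-ct)$. Hence
\begin{equation}\label{eq:stat}
cDm=|u|^2m-\kappa u\bar q,\qquad cDq+\omega q=|u|^2q+u\bar m-\kappa q .
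\end{equation}
Being nonzero elements of $L^2_+$, the functions $u$ and $q$ are nonzero almost everywhere. If $c=0$, the first equation gives $u\bar m=\kappa q$, and the second then gives $|u|^2=\omega$ a.e. This is impossible, so $c\neq0$.

Let $\kappa\to\infty$. By the spectral theorem, $\kappa q\to u$ in $L^2$ and $\|h\|^2=(H_u^2q,q)\le\|u\|^2/\kappa$. Since $|m|\leq1$, both $|u|^2m$ and $\kappa u\bar q$ tend to $|u|^2$ in $L^1$. The first equation in \eqref{eq:stat} then yields
\[
\|h\|_{L^\infty}\leq\|Dm\|_{L^1}\longrightarrow0 .
\]
For large $\kappa$, the map $f\mapsto\Pi(\bar hf)$ therefore has norm less than $1$ on $L^2$ and on $L^6$. By \eqref{eq:sphere}, $u-\Pi(\bar hu)=\kappa q\in L^2\cap L^\infty$. Summing the Neumann series, we get $u\in L^6$.

It follows that $\kappa q=\Pi(u\bar m)$ is bounded in $L^6$ as $\kappa\to\infty$. Applying $\Pi$ to the second equation in \eqref{eq:stat}, we find
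\[
cD(\kappa q)+\omega\kappa q=\Pi(|u|^2\kappa q).
\]
So $\kappa q$ is bounded in $H^1$, and its limit $u$ belongs to $H^1_+$.
\end{proof}

\section{Rational functions with prescribed spectral data}

Let $S_\tau$, $\tau\geq0$, denote multiplication by $e^{i\tau x}$ on $L^2_+$, so that $\widehat{S_\tau^*f}(\xi)=\hat f(\xi+\tau)$ for $\xi>0$. Write $S_\tau^*=e^{-i\tau X}$. Thus $\widehat{Xf}=i\hat f'$, with domain $\{f;\ \hat f\in H^1(0,\infty)\}$. Put $I(f)=\hat f(0^+)$. A function $f\in L^2_+$ lies in $\Dom X$ if and only if $xf+a\in L^2$ for some constant $a$, and then $Xf=xf+a$. More precisely,
\begin{equation}\label{eq:X}
Xf=xf+\frac{I(f)}{2\pi i},\qquad (Xf,h)-(f,Xh)=-\frac i{2\pi}I(f)\overline{I(h)}
\end{equation}
for $f,h\in\Dom X$. The operator $X$ has no real eigenvalue.

\begin{lemma}\label{lem:real}
Let $\Lambda$ be a positive diagonal $n\times n$ matrix, let $g\in\C^n$, and let $Z$ be a matrix without real eigenvalues such that
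\begin{equation}\label{eq:alg}
Z-Z^*=-\frac i{2\pi}gg^*,\qquad Z\Lambda=\Lambda Z^T .
\end{equation}
Define $U:\C^n\to L^2_+$ by $\widehat{Uf}(\xi)=(e^{-i\xi Z}f,g)$ for $\xi>0$, that is,
\[
Uf(z)=\frac1{2\pi i}\big((Z-z)^{-1}f,g\big).
\]
Then $U$ is an isometry, $XU=UZ$ and $I(Uf)=(f,g)$. The rational function $v=U(\Lambda\bar g)$ satisfies $H_vh=U\Lambda\overline{U^*h}$.
\end{lemma}

\begin{proof}
The spectrum of $Z$ lies in the open lower half-plane, and
\[
\frac d{d\xi}|e^{-i\xi Z}f|^2=-\frac1{2\pi}|(e^{-i\xi Z}f,g)|^2 .
\]
Integrating, we see that $U$ is an isometry. The next two identities are immediate. Finally,
\[
\hat v(\xi+\eta)=\big(e^{-i\xi Z}\Lambda\,\overline{e^{i\eta Z^*}g},\,g\big),\qquad
U^*h=\frac1{2\pi}\int_0^\infty\hat h(\eta)e^{i\eta Z^*}g\,d\eta ,
\]
and the formula for $H_v$ follows from \eqref{eq:HS}.
\end{proof}

Given distinct numbers $\ld_j>0$, numbers $g_j\in\C\setminus\{0\}$ and $\gamma_j\in\R$, $1\le j\le n$, define $Z=Z[\ld,g,\gamma]$ by
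\begin{equation}\label{eq:Z}
Z_{jj}=\gamma_j-\frac{i|g_j|^2}{4\pi},\qquad
Z_{lj}=\frac i{2\pi}\,\frac{\ld_l^2g_l\bar g_j-\ld_l\ld_j\bar g_lg_j}{\ld_j^2-\ld_l^2}\quad(l\neq j).
\end{equation}
This matrix satisfies \eqref{eq:alg} with $\Lambda=\operatorname{diag}(\ld_j)$. It has no real eigenvalue. Indeed, by \eqref{eq:alg}, the eigenspace of a real eigenvalue would be orthogonal to $g$ and invariant under $f\mapsto\Lambda\bar f$. It would then be invariant under $\Lambda^2$ and contain a coordinate vector $\mathbf e_j$, whereas $g_j\neq0$.

We write $v[\ld,g,\gamma]$ for the function $v$ of Lemma \ref{lem:real}, and $e_j[\ld,g,\gamma]=U\mathbf e_j$. These functions depend continuously on the parameters in every $H^s_+$. Adding a constant to all the $\gamma_j$ translates them. For $z\in\C_+$, the vector $y=(e_j[\ld,g,\gamma](z))_j$ is the solution of
\begin{equation}\label{eq:system}
(Z^T-z)y=\frac{\bar g}{2\pi i},\qquad\text{and}\qquad\|(Z^T-z)^{-1}\|\leq\frac1{\im z}.
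\end{equation}

\section{Spectral properties of the operator $H_{u(t)}$}

In this section $u\in H^{1/2}_+$, $H=H_u$ and $K=H^2$. For $h\in L^2_+$, the function $\widehat{Hh}$ is continuous on $[0,\infty)$ and
\begin{equation}\label{eq:IH}
\widehat{Hh}(0)=(u,h).
\end{equation}
Hence $u\in(\Ker H)^\perp=\bigoplus_jE_j$. The first lemma is Lemma 3.4 and Corollary 3.5 of \cite{GG26}. We include a short proof.

\begin{lemma}\label{lem:dom}
We have $E_j\subset\Dom X$ and $P_ju\neq0$. For $f\in E_j$,
\begin{equation}\label{eq:comm}
(\ld_j^2-K)Xf=\frac i{2\pi}\big(I(f)Hu-(f,u)u\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Pi_\tau=1-S_\tau S_\tau^*$. From $S_\tau^*H=HS_\tau$ we get $S_\tau^*KS_\tau=K-H\Pi_\tau H$, and so
\[
S_\tau^*K-KS_\tau^*=S_\tau^*K\Pi_\tau-H\Pi_\tau HS_\tau^* .
\]
By \eqref{eq:HS}, $H\Pi_\tau h=\frac1{2\pi}\int_0^\tau\overline{\hat h(\eta)}S_\eta^*u\,d\eta$. Let $f\in E_j$. Then $\hat f$ is continuous, and $\widehat{HS_\tau^*f}(\eta)=(S_\eta^*u,S_\tau^*f)$. With $\Delta_\tau=(S_\tau^*f-f)/\tau$, it follows that
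\[
(\ld_j^2-K)\Delta_\tau\longrightarrow\frac1{2\pi}\big(\hat f(0)Hu-(f,u)u\big)\quad\text{in }L^2,\text{ as }\tau\to0 .
\]
Since $\ld_j^2$ is isolated in the spectrum, $(1-P_j)\Delta_\tau$ converges. Also, $(\Delta_\tau,h)$ converges whenever $\hat h\in C_c^\infty(0,\infty)$, and $P_j$ maps these $h$ onto the finite dimensional space $E_j$. Hence $P_j\Delta_\tau$ converges too. This proves $f\in\Dom X$ and \eqref{eq:comm}.

By \eqref{eq:IH}, $I(f)=\ld_j^{-2}(u,Hf)$. If $P_ju=0$, then $I=0$ on $E_j$. By \eqref{eq:comm} and \eqref{eq:X}, $X$ then acts on $E_j$ as a self-adjoint operator, and so has a real eigenvalue. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:basis}
The space $E_j$ has an orthonormal basis $e_j,f_{j1},\dots,f_{j,d_j-1}$ of solutions of $Hf=\ld_jf$ such that
\[
P_ju=\ld_j\bar g_je_j,\qquad I(e_j)=\bar g_j\neq0,\qquad I(f_{jk})=0,\qquad Xf_{jk}=\alpha_{jk}f_{jk}+b_{jk}e_j .
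\]
Here $b_{jk}>0$, and the $\alpha_{jk}$ are real and, for fixed $j$, distinct. Put $\gamma_j=\operatorname{Re}(Xe_j,e_j)$, define $Z_{lj}$ by \eqref{eq:Z}, and let
\[
F_j(z)=z-\sum_k\frac{b_{jk}^2}{z-\alpha_{jk}},\qquad w_j=(1-P_j)Xe_j .
\]
Then $w_j=\sum_{l\neq j}Z_{lj}e_l$. On $\C_+$, and almost everywhere on $\R$,
\begin{equation}\label{eq:key}
f_{jk}=\frac{b_{jk}\,e_j}{z-\alpha_{jk}},\qquad (F_j-Z_{jj})\,e_j=w_j-\frac{\bar g_j}{2\pi i}.
\end{equation}
\end{lemma}

\begin{proof}
Applying $P_j$ to \eqref{eq:comm} with $f=P_ju$, we get $I(f)Hf=\|f\|^2f$. So $P_ju$ has a unit multiple $e_j$ with $He_j=\ld_je_j$, and \eqref{eq:IH} gives $(u,e_j)=\ld_jI(e_j)$.

The space $E_j'=E_j\ominus\C e_j$ is invariant under $H$ and orthogonal to $u$. Thus $I=0$ on $E_j'$, and $XE_j'\subset E_j$ by \eqref{eq:comm}. By \eqref{eq:X}, the compression $X'$ of $X$ to $E_j'$ is self-adjoint. An eigenvector $f$ of $X'$ with $(Xf,e_j)=0$ would be an eigenvector of $X$ for a real eigenvalue. Hence there is none, and in particular the eigenvalues $\alpha_{jk}$ of $X'$ are simple.

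Since $(S_\tau^*Hf,h)$ is symmetric in $f$ and $h$, we have $(XHf,h)=(XHh,f)$ on $E_j$. Therefore $X'$ commutes with $H$, and we can choose its unit eigenvectors so that $Hf_{jk}=\ld_jf_{jk}$. The same symmetry and \eqref{eq:X} give
\[
b_{jk}=(Xf_{jk},e_j)=(Xe_j,f_{jk})=\bar b_{jk}.
\]
Changing the sign of $f_{jk}$ if necessary, we have $b_{jk}>0$.

Thus $Xe_j=Z_{jj}e_j+\sum_kb_{jk}f_{jk}+w_j$, and \eqref{eq:key} follows from the first identity in \eqref{eq:X}. Finally, \eqref{eq:comm} gives
\begin{equation}\label{eq:w}
w_j=\frac i{2\pi}(\ld_j^2-K)^{-1}(1-P_j)\big(\bar g_jHu-\ld_jg_ju\big).
\end{equation}
Substituting $u=\sum_l\ld_l\bar g_le_l$, we obtain the expansion of $w_j$.
\end{proof}

Note that $c_j=\ld_j^2|g_j|^2/2\pi$, that $\sum_jc_j<\infty$, and that
\begin{equation}\label{eq:Zbound}
|Z_{lj}|\leq C_j\ld_l|g_l|\qquad(l\neq j).
\end{equation}
The evolution of these data was found for rational solutions in \cite{Po2,GP1}. We need it for all solutions.

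\begin{proposition}\label{prop:evol}
Let $u_0\in H^{1/2}_+$. The bases of Lemma \ref{lem:basis} for $u(t)$ can be chosen so that $\ld_j$, $d_j$, $\alpha_{jk}$ and $b_{jk}$ are constant, while
\[
g_j(t)=e^{it\ld_j^2/2}g_j,\qquad\gamma_j(t)=\gamma_j+c_jt .
\]
\end{proposition}

\begin{proof}
Let $H=H_{u_0}$ and $K=H^2$. For $f\in L^2_+$ and $z\in\C_+$, define
\begin{align*}
L(t)f&=\frac1{2\pi}\int_0^t(f,e^{-i\tau K}u_0)\,e^{-i\tau K}u_0\,d\tau,\\
W_tf(z)&=\frac1{2\pi i}\,I\big((X+L(t)-z)^{-1}f\big).
\end{align*}
We use the explicit formula of \cite[Section 2]{GP2}, in the form given in \cite[Section 2]{GG26}: if $u_0\in H^1_+$, then $W_t$ is unitary on $L^2_+$ and
\begin{equation}\label{eq:explicit}
u(t)=W_te^{-itK}u_0,\qquad H_{u(t)}=W_te^{-itK}HW_t^* .
\end{equation}
(In these references, $W_te^{-itK/2}$ is the unitary propagator of the Lax pair.)

For $u_0\in H^{1/2}_+$, take $u_0^n\in H^1_+$ tending to $u_0$ in $H^{1/2}_+$. Then $H_{u_0^n}\to H$ and $L^n(t)\to L(t)$ in operator norm. The resolvent identity gives
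\[
|W^n_tf(z)-W_tf(z)|\leq C_z\|L^n(t)-L(t)\|\,\|f\| .
\]
Hence $W_t$ is a contraction, and $(W_t^n)^*\to W_t^*$ on reproducing kernels, and therefore strongly. So \eqref{eq:explicit} passes to the weak limit. Since the $\dot H^{1/2}$ norm is conserved,
\[
\|H\|_{HS}=\|H_{u(t)}\|_{HS}\leq\|W_te^{-itK}H\|_{HS}\leq\|H\|_{HS}.
\]
Thus the contraction $W_t$ preserves the norm of every $e_j$ and $f_{jk}$, and $W_t^*W_t=1$ on $\bigoplus_jE_j$.

By \eqref{eq:explicit}, the singular values of $u(t)$ are the $\ld_j$. The functions
\[
e_j(t)=e^{-it\ld_j^2/2}W_te_j,\qquad f_{jk}(t)=e^{-it\ld_j^2/2}W_tf_{jk}
\]
form orthonormal bases of the eigenspaces and solve $H_{u(t)}f=\ld_jf$. Moreover, $u(t)=\sum_j\ld_j\overline{g_j(t)}e_j(t)$. For $f\in\Dom X$, the definition of $W_t$ gives
\[
W_t(X+L(t))f=zW_tf+\frac{I(f)}{2\pi i},
\]
which means that $XW_tf=W_t(X+L(t))f$ and $I(W_tf)=I(f)$. It remains to observe that $L(t)f_{jk}=0$ and $(L(t)e_j,e_j)=c_jt$.
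\end{proof}

If $u$ is rational with simple singular values, then \eqref{eq:key} reduces to \eqref{eq:system}, so $u=v[\ld,g,\gamma]$. Conversely, by Lemma \ref{lem:real}, the data of $v[\ld,g,\gamma]$ are $(\ld,g,\gamma)$. We recover the formula of \cite{Po2}:
\begin{equation}\label{eq:multi}
\Phi(t)\,v[\ld,g,\gamma]=v[\ld,g(t),\gamma(t)].
\end{equation}
In particular, a breather of velocity $c$ satisfies $B(t,\cdot+ct)=v[\ld,g(t),\gamma]$.

The next estimate is the one that fixes the scale of the bubbles.

\begin{lemma}\label{lem:w}
Let $u_0\in H^{1/2}_+$. For every $j$ and every $2\leq r<\infty$, $\sup_{t\in\R}\|w_j(t)\|_{L^r}<\infty$.
\end{lemma}

\begin{proof}
Fix $0<\sigma<\frac12$, and give $H^\sigma_+$ the norm defined by the weight $(1+\xi)^\sigma$. Write $H=H_{u(t)}$ and $K=H^2$. We have
\[
\frac{1+\xi}{1+\eta}\leq\frac{\xi+\eta}\eta,\qquad\int_0^\zeta\Big(\frac\zeta\eta\Big)^{2\sigma}d\eta=\frac\zeta{1-2\sigma}.
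\]
By \eqref{eq:HS}, $H$ is therefore Hilbert--Schmidt on $H^\sigma_+$, with norm at most $(1-2\sigma)^{-1/2}\|H\|_{HS}$. So $K$ is of trace class on $H^\sigma_+$, uniformly in $t$.

The trace of $K^n$ on $H^\sigma_+$ is an absolutely convergent cyclic integral of $2n$ weighted kernels, in which the weights cancel. It thus equals the trace on $L^2_+$. Hence, on $H^\sigma_+$ as well,
\[
\det(1-K/\zeta)=\prod_l(1-\ld_l^2/\zeta)^{d_l},
\]
and this does not depend on $t$. Every trace class operator $T$ with $\det(1-T)\ne0$ satisfies
\[
\|(1-T)^{-1}\|\leq\frac{\exp\|T\|_{\mathrm{tr}}}{|\det(1-T)|};
\]
see \cite[Chapter V, Theorem 5.1]{GK}. Consequently $(\zeta-K)^{-1}$ is bounded on $H^\sigma_+$, uniformly for $t\in\R$ and $\zeta$ on a small circle around $\ld_j^2$. On this circle,
\[
(\ld_j^2-K)^{-1}(1-P_j)=\frac1{2\pi i}\oint(\zeta-K)^{-1}\frac{d\zeta}{\zeta-\ld_j^2}.
\]
Since $u(t)$ and $Hu(t)$ are bounded in $H^\sigma_+$, so is $w_j(t)$, by \eqref{eq:w}. The Sobolev embedding completes the proof.
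\end{proof}

\section{Resolution into breathers and bubbles}

Fix $u_0\in H^{1/2}_+$. All limits in this section are taken as $|t|\to\infty$. For $c\in\V$, the set $J_c=\{j;\ c_j=c\}$ is finite. Let $\NN$ be the set of all pairs $(\alpha_{jk},b_{jk}^2/c_j)$. For $\nu\in\NN$, let $J_\nu$ be the set of $j$ such that $\nu=(\alpha_{jk},b_{jk}^2/c_j)$ for some $k$. This $k$ is unique, and we write $f_j^\nu=f_{jk}$ and $b_j=b_{jk}$. Each $j$ belongs to exactly $d_j-1$ of the sets $J_\nu$. Put
\[
\Gamma_c(t)=\sum_{j\in J_c}\ld_j\big(e_j(t),\cdot\big)e_j(t),\qquad
\Gamma_\nu(t)=\sum_{j\in J_\nu}\ld_j\big(f^\nu_j(t),\cdot\big)f^\nu_j(t).
\]
Then
\begin{equation}\label{eq:decomp}
H_{u(t)}=\sum_{\mu\in\V\cup\NN}\Gamma_\mu(t).
\end{equation}
The terms are orthogonal for the Hilbert--Schmidt product, and $\|\Gamma_\mu(t)\|_{HS}^2=\sum_{j\in J_\mu}\ld_j^2$. We shall show that each of them is asymptotically a Hankel operator.

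\begin{lemma}\label{lem:limit}
Let $(\ld,g,\gamma)$ be as in \eqref{eq:Z}, and let $g_j(t)=e^{it\ld_j^2/2}g_j$. Let $y_j(t)$ be unit vectors of $L^2_+$ such that, for every $z\in\C_+$,
\[
\big(Z[\ld,g(t),\gamma]^T-z\big)\,y(t,z)=\frac{\overline{g(t)}}{2\pi i}+o(1).
\]
Then $\|y_j(t)-e_j[\ld,g(t),\gamma]\|\to0$ for each $j$.
\end{lemma}

\begin{proof}
By \eqref{eq:system}, the difference tends to $0$ pointwise in $\C_+$, hence weakly. The functions $e_j[\ld,g(t),\gamma]$ stay in a compact subset of the unit sphere of $L^2_+$. So $(y_j(t),e_j[\ld,g(t),\gamma])\to1$.
\end{proof}

Let $B_c(t)=v[\ld,g(t),\gamma(t)]$, where only the indices in $J_c$ are kept. By \eqref{eq:multi}, this is a breather of velocity $c$.

\begin{proposition}\label{prop:travel}
For $j\in J_c$, the function $e_j(t,\cdot+ct)$ is within $o(1)$ of a compact subset of $L^2_+$. Moreover,
\[
\Big\|\sum_{j\in J_c}\ld_j\overline{g_j(t)}e_j(t)-B_c(t)\Big\|\to0,\qquad\|\Gamma_c(t)-H_{B_c(t)}\|_{HS}\to0 .
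\]
\end{proposition}

\begin{proof}
Fix $z\in\C_+$ and evaluate \eqref{eq:key} at $z+ct$. For each $l$,
\[
F_l(z+ct)-Z_{ll}(t)=z-Z_{ll}(0)+(c-c_l)t+o(1),
\]
and $w_l(t,z+ct)$ is bounded. Hence $e_l(t,z+ct)\to0$ for $l\notin J_c$. By Bessel's inequality, $\sum_l|e_l(t,z+ct)|^2\leq(4\pi\im z)^{-1}$. Together with \eqref{eq:Zbound}, this shows that the indices $l\notin J_c$ contribute $o(1)$ to $w_j(t,z+ct)$. So Lemma \ref{lem:limit} applies to $y_j(t)=e_j(t,\cdot+ct)$, $j\in J_c$. The conclusions follow from it and from Lemma \ref{lem:real}.
\end{proof}

To treat $\Gamma_\nu$, we identify an antilinear Hilbert--Schmidt operator $\Gamma$ with its kernel $k\in L^2((0,\infty)^2)$, through
\[
\widehat{\Gamma h}(\xi)=\frac1{2\pi}\int_0^\infty k(\xi,\eta)\overline{\hat h(\eta)}\,d\eta .
\]
The kernels of the form $\hat v(\xi+\eta)$ form a closed subspace. We keep the notation $H_v$ for the corresponding operators. Here $v$ is now any holomorphic function, modulo constants, with $v'\in L^2(\C_+)$, and $\|H_v\|_{HS}^2=\frac1\pi\int_{\C_+}|v'|^2$.

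The orthogonal projector $\PP$ onto this subspace averages a kernel over the segments $\xi+\eta=\text{const}$. The kernel of $(f,\cdot)f$ is $\hat f(\xi)\hat f(\eta)$, and so
\begin{equation}\label{eq:proj}
\PP\big[(f,\cdot)f\big]=H_v,\qquad v'=2\pi if^2 .
\end{equation}
As $\PP$ is a contraction, this contains Carleman's inequality
\begin{equation}\label{eq:carleman}
\int_{\C_+}|f|^4\leq\frac1{4\pi}\|f\|^4,\qquad f\in L^2_+ .
\end{equation}

\begin{lemma}\label{lem:conc}
For $\nu\in\NN$, $j\in J_\nu$ and $\eps>0$, we have $\int_{\C_+\setminus\Omega^\eps_\nu(t)}|f_j^\nu(t)|^4\to0$.
\end{lemma}

\begin{proof}
We may assume $\eps<1$. Write $\nu=(\alpha,\beta)$, $f=f_j^\nu(t)$ and $x_\nu=x_\nu(t)$. Choose $\delta>0$ such that $\widetilde F_j(x)=F_j(x)+b_j^2/(x-\alpha)$ is bounded on $A=[\alpha-\delta,\alpha+\delta]$. By Proposition \ref{prop:travel}, the mass of $e_j(t)$ escapes to infinity. The first identity in \eqref{eq:key} then gives $\|f\|_{L^2(\R\setminus A)}\to0$.

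On $A$, we use both identities in \eqref{eq:key} and the relation $b_j^2=\beta c_j$. They give
\[
f=\frac{b_j}{\Delta}\Big(w_j(t)-\frac{\overline{g_j(t)}}{2\pi i}\Big),\qquad
\Delta=-c_jt(x-x_\nu)+(x-\alpha)\big(\widetilde F_j(x)-Z_{jj}(0)\big).
\]
The last term of $\Delta$ is $O(|x-x_\nu|+|t|^{-1})$. Hence there is a constant $M$ such that $|\Delta|\geq\frac12c_j|t||x-x_\nu|$ for $|x-x_\nu|\geq Mt^{-2}$ and large $|t|$. For $|x-x_\nu|\leq Mt^{-2}$, we have $|\im\Delta|=|x-\alpha||g_j|^2/4\pi\gtrsim|t|^{-1}$. Thus
\[
|\Delta|\gtrsim|t|\big(|x-x_\nu|+t^{-2}\big)\quad\text{on }A .
\]
By Lemma \ref{lem:w} and H\"older's inequality, for every $4<r<\infty$ and $\rho>0$,
\[
\|f\|_{L^2(A\cap\{|x-x_\nu|>\rho\})}\leq C_r|t|^{-1}\rho^{-\frac12-\frac1r},\qquad
\|f\|_{L^4(A)}\leq C_r|t|^{\frac12+\frac2r}.
\]

Take $\rho=|t|^{-2+\eps/2}$, $r>16/\eps$, and $h=\Pi(f\mathbf 1_{|x-x_\nu|\leq\rho})$. The first bound gives $\|f-h\|\to0$. By \eqref{eq:carleman}, it is enough to prove the lemma for $h$. The second bound and the boundedness of $\Pi$ on $L^4$ give
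\[
\int_{0<\im z\leq|t|^{-2-\eps}}|h|^4\leq C|t|^{-2-\eps}|t|^{2+\frac8r}\to0 .
\]
For $|z-x_\nu|\geq|t|^{-2+\eps}$, Cauchy's formula gives $|h(z)|\leq C\rho^{1/2}/|z-x_\nu|$. The integral of $|h|^4$ over this region is $O(\rho^2|t|^{4-2\eps})=O(|t|^{-\eps})$.
\end{proof}

For $\mu\in\V\cup\NN$, define $V_\mu(t)$ by $H_{V_\mu(t)}=\PP\Gamma_\mu(t)$.

\begin{proposition}\label{prop:hankel}
For $\nu\in\NN$ and $0<\eps<1$,
\begin{equation}\label{eq:Vconc}
\int_{\C_+\setminus\Omega^\eps_\nu(t)}|V_\nu(t)'|^2\to0,\qquad
\int_0^{|t|^{2-\eps}}\xi\,|\widehat{V_\nu(t)}|^2d\xi\to0,
\end{equation}
and $\|\Gamma_\nu(t)-H_{V_\nu(t)}\|_{HS}\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq:proj}, $V_\nu'=2\pi i\sum_{j\in J_\nu}\ld_j(f_j^\nu)^2$. The series converges in $L^2(\C_+)$ uniformly in $t$, because $\PP$ is a contraction. So Lemma \ref{lem:conc} gives the first limit. The second follows from the identity
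\[
\int_{\im z>Y}|V_\nu'|^2=\frac1{4\pi}\int_0^\infty\xi e^{-2Y\xi}|\widehat{V_\nu}|^2d\xi,\qquad Y=|t|^{-2+\eps}.
\]

For distinct elements of $\NN$, the sets $\Omega^\eps_\nu(t)$ are disjoint when $|t|$ is large. For $c\in\V$, Proposition \ref{prop:travel} shows that $V_c(t)'$ tends to $0$ in $L^2$ on bounded subsets of $\C_+$. Therefore $\langle\PP\Gamma_\mu,\PP\Gamma_\nu\rangle_{HS}\to0$ for every $\mu\neq\nu$. The series \eqref{eq:decomp} converges uniformly in $t$, and $\PP H_{u(t)}=H_{u(t)}$. Hence
\begin{equation}\label{eq:pair}
\|\Gamma_\nu\|_{HS}^2=\langle H_{u(t)},\Gamma_\nu\rangle_{HS}=\langle H_{u(t)},\PP\Gamma_\nu\rangle_{HS}=\|\PP\Gamma_\nu\|_{HS}^2+o(1).
\end{equation}
Since $\PP$ is an orthogonal projector, $\|\Gamma_\nu-\PP\Gamma_\nu\|_{HS}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:res}]
For each $\nu\in\NN$ we construct $R_\nu(t)\in H^{1/2}_+$ with
\begin{equation}\label{eq:R}
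\|R_\nu(t)\|\to0,\qquad\|H_{R_\nu(t)}-\Gamma_\nu(t)\|_{HS}\to0 .
\end{equation}
By Proposition \ref{prop:hankel}, such a family is a bubble at $\nu$, and it satisfies (ii). Property (i) holds by the definition of $B_c$. Let $\mathcal E(t)$ be the function inside the norm in \eqref{eq:res}. By \eqref{eq:decomp}, \eqref{eq:R} and Proposition \ref{prop:travel},
\[
\|\mathcal E(t)\|^2\to2\pi\sum_{c\in\V\setminus\V'}c\,|J_c|,\qquad
\|\mathcal E(t)\|^2_{\dot H^{1/2}}\to2\pi\sum_{\mu\notin\V'\cup\NN'}\ \sum_{j\in J_\mu}\ld_j^2 .
\]
These are remainders of convergent series, which proves \eqref{eq:res}. It remains to construct $R_\nu$.

\smallskip
\emph{The case where $J_\nu$ is infinite.} Put $\widehat{R_\nu}=\mathbf 1_{\xi>|t|}\widehat{V_\nu}$. Then $\|R_\nu\|^2\leq|t|^{-1}\|V_\nu\|^2_{\dot H^{1/2}}$, and \eqref{eq:R} follows from Proposition \ref{prop:hankel}.

\smallskip
\emph{The case where $|J_\nu|=n<\infty$.} By the theorem of Adamyan, Arov and Krein \cite[Chapter 4]{Pe}, a compact Hankel operator has a Hankel approximant of rank at most $n$ whose distance to it in operator norm is its $(n+1)$-st singular value, counted with multiplicity. By Kronecker's theorem \cite[Chapter 1]{Pe}, this approximant is $H_R$ for a rational function $R\in L^2_+$. The degree of $R$ is the rank of $H_R$, and the range of $H_R$ contains $\frac1{x-p}$ for each pole $p$ of $R$ \cite[Theorem 2.1]{Po1}.

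We apply this to $H_{V_\nu}$ and set $R_\nu=R$. Since $\Gamma_\nu$ has rank $n$, the $(n+1)$-st singular value of $H_{V_\nu}$ tends to $0$. So $H_R-\Gamma_\nu\to0$ in operator norm, and also in Hilbert--Schmidt norm, because its rank is at most $2n$. For large $|t|$, the rank of $H_R$ is then $n$, and its nonzero singular values are bounded below. Consequently, the unit vectors in its range are within $o(1)$ of the span of the $f_j^\nu(t)$.

Let $p$ be a pole of $R$, and let $h_p$ be the normalization of $\frac1{x-p}$. By Lemma \ref{lem:conc} and \eqref{eq:carleman}, $\int_{\C_+\setminus\Omega^\eps_\nu(t)}|h_p|^4\to0$. The integral of $|h_p|^4$ over the disk $|z-\bar p|<\frac12|\im p|$ is a positive absolute constant. So this disk meets $\Omega^\eps_\nu(t)$, and $\bar p\in\Omega^{2\eps}_\nu(t)$ for large $|t|$. This proves (iii).

Finally, let $\theta=\prod_p\frac{x-\bar p}{x-p}$, the poles being repeated according to multiplicity. Then $\Pi(R\bar\theta)=0$, so $R=H_R(1-\theta)$. Since $\|1-\theta\|\leq\sum_p(4\pi|\im p|)^{1/2}\to0$, we get $\|R\|\to0$.

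\smallskip
\emph{The case where $u_0$ is rational.} There are now finitely many indices. Let $\nu=(\alpha,\beta)$, fix $\zeta\in\C_+$, and put $z=x_\nu(t)+\zeta/t^2$. For $l\notin J_\nu$, either $F_l(z)$ is bounded, or $F_l(z)=c't+O(1)$ with $c'\neq c_l$. So $|F_l(z)-Z_{ll}(t)|\gtrsim|t|$. Lemma \ref{lem:w} with $r=4$ gives $w_l(t,z)=O(|t|^{1/2})$. Hence $e_l(t,z)\to0$ by \eqref{eq:key}.

For $j\in J_\nu$, put $\rho_j=\beta/b_j$, and consider the unit vectors of $L^2_+$ given by $y_j(t,\zeta)=-t^{-1}f_j^\nu(t,z)$. With $\widetilde F_j$ as in the proof of Lemma \ref{lem:conc},
\[
e_j(t,z)=\rho_jy_j(t,\zeta)+o(1),\qquad F_j(z)-c_jt=\rho_j^{-2}\zeta+\widetilde F_j(\alpha)+o(1).
\]
We multiply the second identity in \eqref{eq:key} by $\rho_j$. This gives the hypothesis of Lemma \ref{lem:limit} for the data
\[
\ld_j,\qquad\tilde g_j=\rho_jg_j,\qquad\tilde\gamma_j=\rho_j^2\big(\gamma_j-\widetilde F_j(\alpha)\big),\qquad j\in J_\nu .
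\]
Hence \eqref{eq:R} holds for $R_\nu(t,x)=v[\ld,\tilde g(t),\tilde\gamma]\big(t^2(x-x_\nu(t))\big)$, which clearly satisfies (iii). Since $\ld_j^2|\tilde g_j|^2/2\pi=\rho_j^2c_j=\beta$ for all $j\in J_\nu$, the solution $\widetilde B_\nu$ with datum $v[\ld,\tilde g,\tilde\gamma]$ is a breather of velocity $\beta$. Now (iv) follows from \eqref{eq:multi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
By interpolation, each $R_\nu(t)$ tends to $0$ in $H^s$ for $s<\frac12$. If some singular value is multiple, take $\nu\in\NN$. By \eqref{eq:pair}, the $\dot H^{1/2}$ product of $u(t)$ and $V_\nu(t)$ is a positive constant. By \eqref{eq:Vconc} and the Cauchy--Schwarz inequality,
\[
\liminf_{|t|\to\infty}\int_{|t|^{2-\eps}}^\infty\xi\,|\widehat{u(t)}|^2d\xi>0 .
\]
So $\|u(t)\|_{H^s}\gtrsim|t|^{(2-\eps)(s-1/2)}$ for $s>\frac12$, and $\eps\in(0,1)$ is arbitrary.
\end{proof}

\section{Orbital instability of traveling waves}

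For $\eta>0$, let $\mathcal D_\eta$ be the set of functions $v[\ld,g,\gamma]$ whose velocities $c_j$ are distinct and smaller than $\eta$. By Theorem \ref{th:res}, a solution with datum in $\mathcal D_\eta$ is, up to $o(1)$ in $L^2$, a finite sum of traveling waves. These waves move apart, and each has $L^2$ norm less than $\sqrt{2\pi\eta}$. Hence, for every $h\in L^2$,
\begin{equation}\label{eq:dust}
\limsup_{|t|\to\infty}\ \sup_{y\in\R}\big|(u(t),h(\cdot-y))\big|\leq\sqrt{2\pi\eta}\,\|h\| .
\end{equation}

\begin{lemma}\label{lem:split}
Let $0\leq s<\frac12$. The data of breathers are dense in $H^s_+$, and so is $\mathcal D_\eta$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Rational functions are dense in $H^s_+$, and those with simple singular values are dense among the rational functions of each degree \cite[Section 1.2]{Po2}. So it suffices to approximate $v=v[\ld,g,\gamma]$. We claim that, for any decomposition $c_j=\sum_mc_{jm}$ into finitely many positive terms, $v$ is a limit in $H^s_+$ of functions of the same form whose velocities are the $c_{jm}$.

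The claim gives the density of $\mathcal D_\eta$ at once. For breathers, we first change the $|g_j|$ slightly so that all the $c_j$ are integer multiples of one number $c$, and then take $c_{jm}=c$.

To prove the claim, put $\tau_{jm}=(c_{jm}/c_j)^{1/2}$. Choose distinct numbers $\ld^\eps_{jm}$ tending to $\ld_j$ as $\eps\to0$, and set
\[
g^\eps_{jm}=\tau_{jm}\frac{\ld_j}{\ld^\eps_{jm}}g_j,\qquad\gamma_{jm}^\eps=\gamma_j,\qquad v^\eps=v[\ld^\eps,g^\eps,\gamma^\eps].
\]
The velocities of $v^\eps$ are the $c_{jm}$. When $g_l\bar g_j$ is real, the off-diagonal entry in \eqref{eq:Z} simplifies to
\[
Z_{lj}=-\frac i{2\pi}\,\frac{\ld_l}{\ld_l+\ld_j}\,g_l\bar g_j .
\]
This applies to any two indices $jm$ and $jm'$. Therefore $Z[\ld^\eps,g^\eps,\gamma^\eps]$ converges to the matrix $Z^0$ with entries
\[
Z^0_{lm',jm}=\tau_{lm'}\tau_{jm}Z_{lj}\quad(l\neq j),\qquad
Z^0_{jm',jm}=\gamma_j\delta_{mm'}-\frac i{4\pi}\tau_{jm'}\tau_{jm}|g_j|^2 .
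\]
The isometry $\iota\mathbf e_j=\sum_m\tau_{jm}\mathbf e_{jm}$ satisfies $Z^0\iota=\iota Z$. Moreover, $g^\eps\to\iota g$ and $\Lambda^\eps\overline{g^\eps}\to\iota\Lambda\bar g$. By the resolvent bound in \eqref{eq:system}, $v^\eps(z)\to v(z)$ for each $z\in\C_+$. Since $\|v^\eps\|^2=2\pi\sum c_{jm}=\|v\|^2$, the convergence holds in $L^2$. Finally, $\|v^\eps\|^2_{\dot H^{1/2}}=2\pi\sum(\ld^\eps_{jm})^2$ is bounded, and the claim follows by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
The case $s=\frac12$ is \cite[Theorem 1.3]{Po1}.

Let $s<\frac12$. By Lemma \ref{lem:split}, every neighborhood of $\phi$ contains some $u_0\in\mathcal D_\eta$ with $\|u_0\|\geq\frac12\|\phi\|$, for any $\eta>0$. By \eqref{eq:dust},
\[
\liminf_{|t|\to\infty}\dist_{L^2}(u(t),\mathcal C)^2\geq\|u_0\|^2+\|\phi\|^2-2\sqrt{2\pi\eta}\,\|\phi\| .
\]
This is at least $\|\phi\|^2$ if $\eta$ is small.

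Let $s>\frac12$. Write $\phi=v[\ld_1,g_1,\gamma_1]$ and $\kappa=|g_1|^2/2\pi$. For $\delta\geq0$, put $\Lambda_\delta=\operatorname{diag}(\ld_1,\delta,\delta)$, $g=(g_1,g_1,0)^T$ and
\[
Z_\delta=\begin{pmatrix}
\gamma_1-\frac{i\kappa}2&-\frac{i\kappa\ld_1}{\ld_1+\delta}&0\\[3pt]
-\frac{i\kappa\delta}{\ld_1+\delta}&-\frac{i\kappa}2&1\\[3pt]
0&1&0
\end{pmatrix}.
\]
The relations \eqref{eq:alg} hold. The eigenvalues of $Z_0$ are $\gamma_1-\frac{i\kappa}2$ and the roots of $\zeta^2+\frac{i\kappa}2\zeta-1$, and they all have negative imaginary part. So, for small $\delta>0$, Lemma \ref{lem:real} provides a rational function $v_\delta$ with the double singular value $\delta$. Its Fourier transform $(e^{-i\xi Z_\delta}\Lambda_\delta\bar g,g)$ decays exponentially, uniformly for small $\delta$. As $\delta\to0$, it converges to
\[
\ld_1\bar g_1^2\,e^{-i\xi(\gamma_1-i\kappa/2)}=\hat\phi(\xi).
\]
Hence $v_\delta\to\phi$ in $H^s_+$. By Corollary \ref{cor:growth}, $\|\Phi(t)v_\delta\|_{H^s}\to\infty$.
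\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
For $n\geq1$, consider the sets
\begin{align*}
\mathcal O_n&=\Big\{u_0\in H^s_+;\ \sup_x|\Phi(t)u_0(x+i)|<\tfrac1n\ \text{ for some }t>n\Big\},\\
\mathcal O'_n&=\Big\{u_0\in H^s_+;\ \|\Phi(t)u_0(\cdot+y)-u_0\|<\tfrac1n\ \text{ for some }t>n,\ y\in\R\Big\}.
\end{align*}
They are open, because each $\Phi(t)$ is continuous on $L^2_+$. Taking for $h$ in \eqref{eq:dust} the reproducing kernel at $i$, we see that $\mathcal O_n$ contains $\mathcal D_\eta$ for small $\eta$. The set $\mathcal O_n'$ contains the datum of every breather. Indeed, $B(t,\cdot+ct)=v[\ld,g(t),\gamma]$, and $g(t)$ returns arbitrarily close to $g$ at arbitrarily large times. By Lemma \ref{lem:split}, all these sets are dense. By Baire's theorem, their intersection is a dense $G_\delta$ subset of $H^s_+$, and its elements have both stated properties.
\end{proof}

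\begin{thebibliography}{9}

\bibitem{GG10} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{43} (2010), 761--810.

\bibitem{GG26} P. G\'erard and S. Grellier, \emph{Soliton and breather resolution for the cubic Szeg\H{o} flow on the line}, preprint (2026), arXiv:2606.20775.

\bibitem{GP1} P. G\'erard and A. Pushnitski, \emph{An inverse problem for Hankel operators and turbulent solutions of the cubic Szeg\H{o} equation on the line}, J. Eur. Math. Soc.; arXiv:2202.03783.

\bibitem{GP2} P. G\'erard and A. Pushnitski, \emph{The cubic Szeg\H{o} equation on the real line: explicit formula and well-posedness on the Hardy class}, Comm. Math. Phys. \textbf{405} (2024); arXiv:2307.06734.

\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, Transl. Math. Monogr. 18, Amer. Math. Soc., Providence, 1969.

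\bibitem{Pe} V. V. Peller, \emph{Hankel operators and their applications}, Springer, New York, 2003.

\bibitem{Po1} O. Pocovnicu, \emph{Traveling waves for the cubic Szeg\H{o} equation on the real line}, Anal. PDE \textbf{4} (2011), 379--404; arXiv:1001.4037.

\bibitem{Po2} O. Pocovnicu, \emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications}, Discrete Contin. Dyn. Syst. \textbf{31} (2011), 607--649; arXiv:1012.2943.

\end{thebibliography}

\end{document}
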